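\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\End}{{\rm End}}
\newcommand{\id}{{\rm id}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Fix}{{\rm Fix}}

\title{Superconnections, B\'ezout inequalities and periodic points on compact complex manifolds}
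\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the number of isolated periodic points of a meromorphic self-map of an
arbitrary compact complex manifold, whose orbits avoid the indeterminacy set, grows at most
exponentially with the period. For a holomorphic map, the rate of growth is bounded by the
algebraic entropy, hence by the topological entropy. No K\"ahler or pluriclosed metric is
needed. The estimates take into account multiplicities and connected components of positive
dimension. They follow from two B\'ezout type inequalities for intersections with excess.
\end{abstract}

\section{Introduction}
\label{introduction}

In this paper we bound the number of periodic points of holomorphic and meromorphic maps on
compact complex manifolds which are not assumed to be K\"ahler.

Artin and Mazur proved that, for a dense set of smooth maps of a compact manifold, the number
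of isolated periodic points of period $n$ grows at most exponentially with $n$
\cite{ArtinMazur}. The growth can be arbitrarily fast for other smooth maps \cite{Kaloshin},
and even for real analytic ones \cite{Asaoka}. One expects that this never happens for a
holomorphic or meromorphic map $f$ of a compact complex manifold $X$; see Problem 1a in
\cite{DinhSibonySurvey} and the discussion which follows it. When $f$ is holomorphic and all
its periodic points are isolated, the Lefschetz formula gives the answer. The difficulty comes
from the components of positive dimension, whose contribution to that formula may be negative.

When $X$ is K\"ahler, the problem was solved by Dinh, Nguy\^en and Truong \cite{DNT}, using the
theory of densities of currents \cite{DinhSibonyDensity}. They bound the rate of growth by the
algebraic entropy of $f$. A uniform B\'ezout inequality on compact K\"ahler manifolds was
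recently obtained by Babaee, Dinh and Green-Tripp \cite{BDG}. Vu extended the theory of
densities under pluriclosedness assumptions on the metric, and solved the problem for all
compact complex surfaces \cite{Vu}. To our knowledge, the case of a general manifold of
dimension at least $3$ was open, even for automorphisms.

The methods of \cite{DNT,Vu} control the mass of positive currents by Stokes' formula. Such a
control is not available in general: Xia and Zhang showed that Monge-Amp\`ere masses are
already unbounded on a Hopf threefold \cite{XiaZhang}. We estimate the dimension of a cohomology
group instead. An intersection is represented by an elliptic complex, and each of its
connected components contributes a direct summand to the cohomology. Dimensions are
non-negative, so the excess components cannot hide the isolated points.

This is explained in Section \ref{complexes}. Since $X$ may have very few holomorphic vector
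bundles, we use the flat superconnections of Block \cite{Block} and Bismut-Shen-Wei \cite{BSW}.
They are a Dolbeault version of the twisted complexes that Toledo and Tong introduced in
intersection theory \cite{ToledoTong}.

In Section \ref{products}, we consider systems of analytic conditions on $n$ points of $X$, in
which each point occurs a bounded number of times. We show that the space of solutions has at
most $c^n$ connected components, isolated solutions being counted with multiplicity (Theorem
\ref{th_products}). The Laplacian of the associated complex on $X^n$ is a sum of $O(n)$ terms,
each involving a bounded number of variables, and we count its zero modes. The use of a
Laplacian to count solutions is in the spirit of Witten \cite{Witten}.

In Section \ref{inverse_images}, we bound the number of points where the graph of a holomorphic
map $g$ meets a fixed analytic set. The bound is the volume of the graph times a power of
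$\log(2+\|Dg\|)$ (Theorem \ref{th_graph}). The proof is a quantitative form of the
Cartan-Serre finiteness argument \cite{CartanSerre}.

The applications to dynamics are given in Section \ref{periodic}. Let $P_n$ be the number of
isolated fixed points of $f^n$ whose orbit avoids the indeterminacy set, counted with
multiplicity. For every meromorphic self-map $f$ of a compact complex manifold we obtain
$$P_n\leq c^n,$$
with a similar statement for correspondences (Theorem \ref{th_meromorphic}). When $f$ is
holomorphic, we prove the sharp estimate
$$\limsup_{n\rightarrow\infty}\frac1n\log P_n\leq h_a(f)\leq h_t(f),$$
where $h_a$ and $h_t$ are the algebraic and topological entropies (Theorem
\ref{th_holomorphic}). We also bound the complexity of dynamical intersections in the sense of
Arnold (Corollary \ref{cor_arnold}). For meromorphic maps, we do not identify the best
constant $c$, see Remarks \ref{rk_final}.

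\section{Complexes attached to analytic sets}
\label{complexes}

Let $M$ be a compact complex manifold and $Z$ a closed complex subspace of $M$, not necessarily
reduced. Intersections and inverse images of subspaces are taken in the sense of ideal sheaves.
We denote by $\nu(Z)$ the number of connected components of $Z$, where a component reduced to
a point $z$ is counted $\dim_\C\Oc_{Z,z}$ times. Our aim in this section is to bound $\nu(Z)$
by the dimension of the kernel of an elliptic operator.

\bigskip

\noindent
{\bf $\bullet$ Flat superconnections.}
Let $\Lambda$ be the graded bundle of forms of bidegree $(0,\bullet)$ on $M$. Tensor products
of graded objects obey the Koszul sign rule, and brackets are supercommutators. A {\it flat
superconnection} is a pair $\Ec=(E,A)$, where $E$ is a smooth $\Z$-graded complex vector bundle
of finite rank and $A$ is a differential operator of total degree $1$ on $\Lambda\otimes E$
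such that
$$A^2=0 \quad\mbox{and}\quad A(\alpha\wedge u)=\dbar\alpha\wedge u+(-1)^q\alpha\wedge Au$$
for every $(0,q)$-form $\alpha$. The smooth sections of $\Lambda\otimes E$ form a bounded
complex of fine sheaves of $\Oc_M$-modules. We denote by $H^\bullet(\Ec)$ the cohomology of
the complex of global sections.

We use the following result, see \cite[Section 4]{Block} and \cite[Chapters 5 and 6]{BSW}.

\begin{theorem}[Block] \label{th_block}
\begin{enumerate}
\item Let $(E,A)$ be a flat superconnection. Near each point of $M$, there are a graded vector
space $F$ and a smooth $\Lambda$-linear isomorphism
$J:\Lambda\otimes E\rightarrow\Lambda\otimes F$ of total degree $0$ such that
$$JAJ^{-1}=\dbar+v,$$
where $v$ is a holomorphic function with values in the endomorphisms of degree $1$ of $F$, and
$v^2=0$.
\item For every coherent sheaf $\mathscr{S}$ on $M$, there is a flat superconnection whose
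cohomology sheaves are $\mathscr{S}$ in degree $0$ and vanish in the other degrees.
\end{enumerate}
\end{theorem}

We call $J$ a {\it gauge} and $(\Oc_{M,x}\otimes F,v)$ a {\it local model} at $x$. By the
Dolbeault lemma, a local model computes the stalks at $x$ of the cohomology sheaves of $\Ec$.

Choose Hermitian metrics on $M$ and $E$, and a unitary connection on $E$, compatible with the
grading. If $\nabla''$ is the $(0,1)$-part of the connection, we can write
\begin{equation} \label{eq_theta}
A=\nabla''+\Theta,
\end{equation}
where $\Theta$ is a smooth section of $\Lambda\otimes\End(E)$ of total degree $1$. So $A$ has
the principal symbol of $\dbar$, and the operator $D:=A+A^*$ is elliptic. By Hodge theory,
$H^\bullet(\Ec)$ is isomorphic to $\ker D=\ker A\cap\ker A^*$.

\bigskip

\noindent
{\bf $\bullet$ Operations.}
If $\phi:M'\rightarrow M$ is holomorphic, we define $\phi^*\Ec$ by pulling back the two terms
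of (\ref{eq_theta}). The tensor product $\Ec_1\otimes\Ec_2$ carries the operator
$A_1\otimes 1+1\otimes A_2$. The flat superconnection $\End(\Ec)$ is the bundle $\End(E)$ with
the operator $[A,\cdot]$. These operations can be performed on gauges, and they induce the
corresponding operations on local models. Moreover, $\End$ commutes with pull-backs and with
tensor products.

\begin{definition} \rm
We say that $\Ec$ is {\it adapted} to $Z$ if it has at each point $x$ a local model with the
following property. If $x\not\in Z$, the model is homotopy equivalent to $0$. If $x\in Z$, it
is homotopy equivalent to a bounded complex of free $\Oc_{M,x}$-modules of finite rank, in
degrees $\leq 0$, whose cohomology in degree $0$ is $\Oc_{Z,x}$.
\end{definition}

We ask nothing about the cohomology in negative degrees. This is why excess intersections are
allowed in the next lemma.

\begin{lemma} \label{lemma_adapted}
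Every closed complex subspace $Z$ of $M$ admits an adapted flat superconnection. If $\Ec$ is
adapted to $Z$ and $\phi:M'\rightarrow M$ is holomorphic, then $\phi^*\Ec$ is adapted to
$\phi^{-1}(Z)$. If $\Ec_1$, $\Ec_2$ are adapted to $Z_1$, $Z_2$, then $\Ec_1\otimes\Ec_2$ is
adapted to $Z_1\cap Z_2$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{th_block} to $\mathscr{S}=\Oc_Z$. A local model at $x$ is a bounded complex
of free modules whose only cohomology is $\Oc_{Z,x}$, in degree $0$. Hence, it is homotopy
equivalent to a finite free resolution of $\Oc_{Z,x}$. This gives the first assertion. Base
change and tensor product preserve homotopy equivalences, and they are right exact. The other
assertions follow.
\end{proof}

\begin{proposition} \label{pr_lower}
If $\Ec$ is adapted to $Z$, then $\nu(Z)\leq\dim H^0(\End(\Ec))$.
\end{proposition}
\begin{proof}
Let $Z_1,\ldots,Z_N$ be the connected components of $Z$, and $U_1,\ldots,U_N$ small disjoint
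neighbourhoods of them. If $Z_j$ is a point $z$, let $V_j$ be a space of holomorphic functions
on $U_j$ which is sent isomorphically onto $\Oc_{Z,z}$. Otherwise, let $V_j$ be the space of
constant functions. We have $\nu(Z)=\sum\dim V_j$.

Outside $Z$, the local models of $\Ec$ are homotopic to $0$, and so are those of $\End(\Ec)$.
A bounded exact complex of fine sheaves is exact on sections. Hence, there is a smooth section
$\tau$ of $\Lambda\otimes\End(E)$ over $M\setminus Z$, of degree $-1$, such that
$[A,\tau]=\id$. Let $\chi_j$ be a smooth function with compact support in $U_j$, equal to $1$
near $Z_j$. For $h\in V_j$, define on $U_j$
$$\sigma_h:=h\,\id-[A,(1-\chi_j)h\tau].$$
This section is smooth and closed. It is equal to $h\,\id$ near $Z_j$ and vanishes outside the
support of $\chi_j$. We extend it by $0$ to $M$.

Assume that $\sum\sigma_{h_j}$ is exact, with $h_j\in V_j$, and take a point $z\in Z_j$. Near
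$z$, the multiplication by $h_j$ is homotopic to $0$ on the complex of sheaves defined by
$\Ec$. It therefore annihilates the stalk $\Oc_{Z,z}$ of the cohomology sheaf of degree $0$.
By the choice of $V_j$, we get $h_j=0$. So $\bigoplus V_j$ injects into $H^0(\End(\Ec))$.
\end{proof}

\section{Intersections in large products}
\label{products}

Let $X$ be a compact complex manifold. Fix integers $r,q\geq 1$ and closed complex subspaces
$B_1,\ldots,B_s$ of $X^r$. We call {\it system in $n$ variables} a family of conditions on
$(x_1,\ldots,x_n)\in X^n$ of the form
$$(x_{i_1},\ldots,x_{i_r})\in B_\sigma,$$
such that each index $i$ occurs in at most $q$ conditions. An index may be repeated within a
condition. A system contains at most $qn$ conditions, and its solutions form a closed complex
subspace of $X^n$.

\begin{theorem} \label{th_products}
There is a constant $c>0$, depending only on $X$, $r$, $q$ and $B_1,\ldots,B_s$, such that the
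space $Z$ of solutions of any system in $n$ variables satisfies $\nu(Z)\leq c^n$.
\end{theorem}

In this section, constants are independent of $n$ and of the system. For each $\sigma$, choose
a flat superconnection $\Ec_\sigma$ adapted to $B_\sigma$, and put
$\Fc_\sigma:=\End(\Ec_\sigma)$. A condition $\gamma$ is given by a map
$p_\gamma:X^n\rightarrow X^r$ and an index $\sigma(\gamma)$. By Lemma \ref{lemma_adapted}, the
product $\bigotimes p_\gamma^*\Ec_{\sigma(\gamma)}$ is adapted to $Z$. Proposition
\ref{pr_lower} gives
\begin{equation} \label{eq_kernel}
\nu(Z)\leq\dim\ker D,
\end{equation}
where $D=A+A^*$ is the operator associated to
$\bigotimes p_\gamma^*\Fc_{\sigma(\gamma)}$ on $X^n$.

Fix once and for all a Hermitian metric on $X$, a unitary connection on the bundle $\Lambda$
of $X$, and metrics and unitary connections on the bundles of the $\Fc_\sigma$, all compatible
with the gradings. We use on $X^n$ the product metrics and the product connection. The
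operator $D$ acts on the sections of
\begin{equation} \label{eq_bundle}
\bigotimes_{i=1}^n\Lambda_i\otimes\bigotimes_\gamma F_\gamma,
\end{equation}
where $\Lambda_i$ is the pull-back of $\Lambda$ by the $i$-th projection and $F_\gamma$ is the
bundle of $p_\gamma^*\Fc_{\sigma(\gamma)}$. Let $\nabla_i$ be the covariant derivative along
the $i$-th factor of $X^n$, in all its real directions. The norm $\|\cdot\|$ is the $L^2$ norm.
The essential point in the following lemma is that the last term contains $n$ and not $n^2$.

\begin{lemma} \label{lemma_garding}
There is a constant $c_1>0$ such that every smooth section $u$ of {\rm (\ref{eq_bundle})}
satisfies
$$\sum_{i=1}^n\|\nabla_iu\|^2\leq 4\|Du\|^2+c_1n\|u\|^2.$$
\end{lemma}
\begin{proof}
By (\ref{eq_theta}), we have $A=\sum_i\nabla''_i+\sum_\gamma\Theta_\gamma$. Here, $\nabla_i''$
is the part of $\nabla''$ which differentiates in $x_i$, and $\Theta_\gamma$ is the pull-back
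by $p_\gamma$ of the term of order $0$ of $\Fc_{\sigma(\gamma)}$. Hence,
$$D=\sum_iD_i+\sum_\gamma V_\gamma\quad\mbox{with}\quad D_i:=\nabla_i''+(\nabla_i'')^*,\quad
V_\gamma:=\Theta_\gamma+\Theta_\gamma^*.$$
We call $D_i$ and $V_\gamma$ the {\it terms} of $D$. They are odd and formally self-adjoint.
There are at most $(q+1)n$ of them.

We compute in local unitary frames pulled back from fixed finite atlases of $X$ and $X^r$. Let
$S_\gamma$ be the set of indices occurring in $\gamma$. The term $V_\gamma$ acts only on
$F_\gamma$ and on the $\Lambda_j$ with $j\in S_\gamma$. Its coefficients depend only on the
$x_j$ with $j\in S_\gamma$. Let $S_i$ be the union of $\{i\}$ and of the sets $S_\gamma$ which
contain $i$. The term $D_i$ differentiates only in $x_i$. It acts only on $\Lambda_i$ and on
the $F_\gamma$ with $i\in S_\gamma$, and its coefficients depend only on the $x_j$ with
$j\in S_i$.

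So each term acts on a bounded number of factors of (\ref{eq_bundle}), and as the identity on
the others, up to the Koszul signs. In particular, its coefficients and their derivatives are
bounded in operator norm, independently of $n$. We say that two terms are {\it neighbours} if
their sets of indices intersect. Each term has a bounded number of neighbours.

Two terms which are not neighbours are odd operators involving distinct variables and distinct
tensor factors. Hence, they anticommute. Consider now two distinct neighbours $T$ and $T'$. We
claim that $TT'+T'T$ has order at most $1$. This is clear unless $T=D_i$ and $T'=D_j$. In that
case, the principal symbols are Clifford multiplications on the two distinct factors
$\Lambda_i$ and $\Lambda_j$, and they anticommute. This proves the claim. The operator
$TT'+T'T$ has bounded coefficients, and it contains a derivative in $x_i$ only if $T$ or $T'$
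is equal to $D_i$.

Finally, $D_i^2$ has the same principal symbol as $\frac12\nabla_i^*\nabla_i$. Their difference
is an operator of order at most $1$ in $x_i$, with bounded coefficients. We now expand
$\|Du\|^2=\langle D^2u,u\rangle$. The pairs which are not neighbours disappear, and we obtain
for some constant $C$
$$\|Du\|^2\geq\frac12\sum_i\|\nabla_iu\|^2-C\sum_i\|\nabla_iu\|\,\|u\|-Cn\|u\|^2.$$
It is enough to use that $C\|\nabla_iu\|\,\|u\|\leq\frac14\|\nabla_iu\|^2+C^2\|u\|^2$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_products}.}
Embed $\Lambda$ and the bundles of the $\Fc_\sigma$ smoothly and isometrically in trivial
bundles of some rank $R$. Then, a section $u$ of (\ref{eq_bundle}) becomes a function
$\widetilde u$ on $X^n$ with values in a Hermitian space of dimension at most $R^{(q+1)n}$, and
$|\widetilde u|=|u|$. At most $q+1$ factors of (\ref{eq_bundle}) depend on $x_i$. Therefore,
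the differential of $\widetilde u$ with respect to $x_i$ is bounded pointwise by
$|\nabla_iu|+C|u|$. Lemma \ref{lemma_garding} implies that
\begin{equation} \label{eq_energy}
\|{\rm d}\widetilde u\|^2\leq c_2n\|\widetilde u\|^2\quad\mbox{for } u\in\ker D.
\end{equation}

Let $\lambda_0\leq\lambda_1\leq\cdots$ be the eigenvalues of the Laplacian on the functions on
$X$. Those of $X^n$ are the sums $\lambda_{j_1}+\cdots+\lambda_{j_n}$. By (\ref{eq_energy}) and
the min-max principle,
\begin{eqnarray*}
\dim\ker D & \leq & R^{(q+1)n}\,\#\big\{(j_1,\ldots,j_n),\
\lambda_{j_1}+\cdots+\lambda_{j_n}\leq c_2n\big\}\\
& \leq & \Big(R^{q+1}e^{c_2}\sum_{j\geq 0}e^{-\lambda_j}\Big)^n.
\end{eqnarray*}
The last series converges by Weyl's law. The theorem follows from (\ref{eq_kernel}).
\hfill $\square$

\begin{remark} \rm \label{rk_singular}
The proof does not use that $X$ is connected or of pure dimension. We deduce an exponential
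bound for the number of isolated solutions, without multiplicity, when $X$ is any compact
reduced complex space. Indeed, put $X_0:=X$ and $X_{j+1}:={\rm Sing}(X_j)$. Let $\widetilde X$
be the disjoint union of desingularizations of the $X_j$ which are isomorphisms over the
regular parts. Each point of $X$ has a preimage near which $\widetilde X\rightarrow X$ is
injective. Hence, every isolated solution lifts to an isolated solution of the system pulled
back to $\widetilde X$.
\end{remark}

\section{Intersections with a graph}
\label{inverse_images}

Let $Y$ and $Y'$ be compact connected Hermitian manifolds, with $m:=\dim Y\geq 1$. Let
$g:Y\rightarrow Y'$ be a holomorphic map and $\Gamma_g\subset Y\times Y'$ its graph. Define
$$\iota:=(\id,g):Y\rightarrow Y\times Y'\quad\mbox{and}\quad L:=2+\max_Y\|Dg\|.$$

\begin{theorem} \label{th_graph}
Let $B$ be a closed complex subspace of $Y\times Y'$. There is a constant $c>0$, independent
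of $g$, such that
$$\nu(\Gamma_g\cap B)\leq c\,\vol(\Gamma_g)\,(\log L)^m.$$
\end{theorem}

In this section, constants are independent of $g$. Let $\Ec$ be adapted to $B$, and put
$(E,A):=\iota^*\End(\Ec)$. We use the fixed metric of $Y$ and the pull-back of a fixed metric
on the bundle of $\End(\Ec)$. Let $\Hc:=\ker(A+A^*)$. Since $\Gamma_g\cap B$ is isomorphic to
$\iota^{-1}(B)$, Lemma \ref{lemma_adapted} and Proposition \ref{pr_lower} give
$$\nu(\Gamma_g\cap B)\leq\dim\Hc.$$

We will factor the identity of $\Hc$ through restrictions of holomorphic functions on pieces
of $\Gamma_g$. The other factors will have norms polynomial in $L$, and the restrictions will
be exponentially close to operators of small rank.

\bigskip

\noindent
{\bf $\bullet$ A Schwarz lemma.}
The following lemma plays the role of Siegel's argument \cite{Siegel}. We replace the counting
of jets by an estimate of the Bergman kernel, as in \cite{Berman}. The result is then uniform
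with respect to the submanifold. Let $\B_t$ denote the ball of center $0$ and radius $t$ in
$\C^p$.

\begin{lemma} \label{lemma_schwarz}
Let $\Gamma$ be a closed complex submanifold of $\B_4$, of pure dimension $m$ and of finite
volume. Let $N\geq 1$. The space of $L^2$ holomorphic functions on $\Gamma$ contains a closed
subspace, of codimension at most $c_mN^m\vol(\Gamma)$, on which
$$\|h\|_{L^2(\Gamma\cap\B_1)}\leq e^{-4N}\|h\|_{L^2(\Gamma)}.$$
The constant $c_m$ depends only on $m$.
\end{lemma}
\begin{proof}
We use the equivalent norm $\|h\|_N^2:=\int_\Gamma|h|^2e^{-N|z|^2}$. Let
$z_0\in\Gamma\cap\B_3$. Write $|z|^2=|z-z_0|^2+2{\rm Re}\,l(z)$, with $l$ holomorphic and
affine. The submanifold $\Gamma$ is minimal and $|he^{-Nl}|^2$ is subharmonic on $\Gamma$. So
the mean value inequality \cite{MichaelSimon} holds on its intersection with the ball of
center $z_0$ and radius $N^{-1/2}$. We get
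$$|h(z_0)|^2e^{-N|z_0|^2}\leq CN^m\|h\|_N^2,$$
where $C$ depends only on $m$. Hence, $\sum|h_j|^2e^{-N|z|^2}\leq CN^m$ on $\Gamma\cap\B_3$
for any orthonormal basis $(h_j)$.

It follows that the positive Hermitian form $\int_{\Gamma\cap\B_3}|h|^2e^{-N|z|^2}$ has trace
at most $CN^m\vol(\Gamma)$. So it has at most $2CN^m\vol(\Gamma)$ eigenvalues larger than
$1/2$. If $h$ is orthogonal to the corresponding eigenvectors, then
$$e^{-N}\int_{\Gamma\cap\B_1}|h|^2\leq\int_{\Gamma\cap\B_3}|h|^2e^{-N|z|^2}
\leq\int_{\Gamma\setminus\B_3}|h|^2e^{-N|z|^2}\leq e^{-9N}\int_\Gamma|h|^2.$$
This is the desired inequality.
\end{proof}

\noindent
{\bf $\bullet$ \v{C}ech complexes.}
Cover $Y\times Y'$ by open sets $U_1^0,\ldots,U_\mu^0$ which are products of coordinate balls.
We assume that each $U_a^0$ is relatively compact in a product of charts on which $\End(\Ec)$
has a gauge $J_a$. Put $\ell:=\mu(m+1)$. Choose products of smaller concentric balls
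$U_a^0\Supset U_a^1\Supset\cdots\Supset U_a^\ell$, such that the $U_a^\ell$ still cover
$Y\times Y'$. These data are independent of $g$. For $I\subset\{1,\ldots,\mu\}$, define
$$\Omega_I^t:=\bigcap_{a\in I}\iota^{-1}(U_a^t)\quad\mbox{and}\quad\Omega_\varnothing^t:=Y.$$

The set $\iota^{-1}(U_a^t)$ is isomorphic to a closed submanifold of $U_a^t$, so it is Stein.
Hence, for $I\not=\varnothing$, the set $\Omega_I^t$ is a pseudoconvex open subset of a fixed
ball of $\C^m$, in the chart of $Y$ with index $\min I$. On $\Omega_I^t$, we always use this
chart and the gauge $J_I:=\iota^*J_{\min I}$. We have $J_IAJ_I^{-1}=\dbar+v_I$. The holomorphic
matrix $v_I$ is bounded by a constant, and $J_I^{\pm1}$ are bounded pointwise by $CL^m$.

Let $\Kc_I^t$ be the space of $L^2$ sections $u$ of $\Lambda\otimes E$ over $\Omega_I^t$ such
that $Au$ is $L^2$. All the norms below are $L^2$ norms. Let $e_1,\ldots,e_\mu$ be odd
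generators of an exterior algebra, and $e_I$ the ordered product of the $e_a$ with $a\in I$.
The \v{C}ech complex is
$$\Kc^t:=\bigoplus_{I\not=\varnothing}e_I\otimes\Kc_I^t,\qquad\dd:=\delta+A,$$
where $\delta$ is the multiplication by $\sum e_a$ followed by restriction. By the sign rule,
$\delta$ and $A$ anticommute. The restriction $\rho:\Kc^t\rightarrow\Kc^{t+1}$ commutes with
$\dd$. For a global section $u$, put $\epsilon u:=\sum e_a\otimes u$. It is a cocycle when
$Au=0$.

The next lemma is the usual collating formula, see \cite{BottTu}.

\begin{lemma} \label{lemma_collate}
There is an operator $\kappa:\Kc^\ell\rightarrow\Kc_\varnothing^\ell$ such that
$\kappa\epsilon=\id$, $\kappa\dd=-A\kappa$ and $\|\kappa\|\leq CL^\mu$.
\end{lemma}
\begin{proof}
Add to $\Kc^\ell$ the component $I=\varnothing$, and extend $\delta$ to it by $\epsilon$. Let
$\widehat\dd$ be the differential of this augmented complex. Let $(\chi_a)$ be the pull-back by
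$\iota$ of a fixed partition of unity with compact supports in the $U_a^\ell$. We have
$|\dbar\chi_a|\leq CL$. Define $s:=\sum\chi_ai_a$, where $i_a$ is the contraction which removes
$e_a$, and where the products by $\chi_a$ are extended by $0$.

We have $[\delta,s]=1$, hence $[\widehat\dd,s]=1+Q$ with $Q:=[A,s]$. The operator $Q$ is given
by multiplications by the $\dbar\chi_a$ and decreases $|I|$ by $1$. So it is nilpotent and of
norm at most $CL$. It commutes with $\widehat\dd$, as $[\widehat\dd,s]$ does. Therefore,
$S:=s(1+Q)^{-1}$ satisfies $[\widehat\dd,S]=1$ and vanishes on the component $I=\varnothing$.

For $w\in\Kc^\ell$, let $\kappa w$ be the component $I=\varnothing$ of $Sw$. The identity
$[\widehat\dd,S]=1$, applied to a global section, gives $\kappa\epsilon=\id$. Applied to an
element of $\Kc^\ell$, it gives $A\kappa+\kappa\dd=0$. The estimate of $\|\kappa\|$ is clear.
\end{proof}

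\noindent
{\bf $\bullet$ Reduction to holomorphic functions.}
Let $I\not=\varnothing$. By H\"ormander's theorem \cite[Theorem 2.2.3]{Hormander}, every
$\dbar$-closed $L^2$ form of positive degree on $\Omega_I^t$ is $\dbar$-exact, with an $L^2$
estimate depending only on the diameter. For an $L^2$ form $u$ of positive degree, let $G_Iu$
be the solution of minimal norm of $\dbar w=u'$, where $u'$ is the orthogonal projection of $u$
on $\ker\dbar$. On functions, we put $G_I:=0$. Let $P_I$ be the Bergman projection on
functions, extended by $0$ to forms of positive degree. We use here the Euclidean metric of
the chart, and we omit the index $t$. These operators are uniformly bounded, they take their
values in the domain of $\dbar$, and on this domain
$$\dbar G_I+G_I\dbar=1-P_I.$$

Define the operators $G$, $P$ and $N_2$ on $\Kc^t$ by letting
$$J_I^{-1}G_IJ_I,\qquad J_I^{-1}P_IJ_I\qquad\mbox{and}\qquad -J_I^{-1}[v_I,G_I]J_I$$
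act on the component $I$. Put $N_1:=-[\delta,G]$. These four operators have norms at most
$CL^{2m}$, and
\begin{equation} \label{eq_homotopy}
\dd G+G\dd=1-T\quad\mbox{with}\quad T:=P+N_1+N_2.
\end{equation}

\begin{lemma} \label{lemma_factor}
The identity of $\Hc$ is a sum of at most $3^\ell$ operators of the form
$S_1\circ\rho P\circ S_2$. The operators $S_1$ and $S_2$ are bounded for the $L^2$ norms, and
$\|S_1\|\,\|S_2\|\leq CL^b$ for some constant $b$.
\end{lemma}
\begin{proof}
Consider $W:=(\rho T)^\ell:\Kc^0\rightarrow\Kc^\ell$ and $u\in\Hc$. By (\ref{eq_homotopy}),
the cocycles $W\epsilon u$ and $\epsilon u$ differ by a coboundary in $\Kc^\ell$. Lemma
\ref{lemma_collate} implies that $\kappa W\epsilon u-u$ is the image by $A$ of an $L^2$
section. Such an image is orthogonal to $\Hc$. So, if $\Pi$ is the orthogonal projection on
$\Hc$, we have
$$\Pi\kappa W\epsilon=\id\quad\mbox{on }\Hc.$$

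Expand $W$ as a sum of words of length $\ell$ in the letters $\rho P$, $\rho N_1$ and
$\rho N_2$. The operator $\rho N_1$ increases $|I|$ by $1$. The operator $\rho N_2$ preserves
$I$ and, in the gauge $J_I$, it decreases the degree of forms by $1$. Therefore, a non-zero
word without the letter $\rho P$ contains at most $\mu-1$ letters $\rho N_1$, and at most $m$
consecutive letters $\rho N_2$. Its length is at most $\mu-1+\mu m<\ell$. We conclude that
every non-zero word of $W$ contains $\rho P$. The lemma follows from the above bounds on the
norms.
\end{proof}

\begin{lemma} \label{lemma_rank}
For every $N\geq 1$ and $0\leq t<\ell$, the operator $\rho P:\Kc^t\rightarrow\Kc^{t+1}$ is the
sum of an operator of rank at most $CN^m\vol(\Gamma_g)$ and of an operator of norm at most
$CL^{3m}e^{-4N}$.
\end{lemma}
\begin{proof}
Fix $I$. The set $\bigcap_{a\in I}U_a^{t+1}$ is relatively compact in
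$\bigcap_{a\in I}U_a^t$. Cover the first one by finitely many coordinate balls, independent of
$g$, such that the concentric balls with four times the radius are contained in the second
one. We apply Lemma \ref{lemma_schwarz} to the part of $\Gamma_g$ in each of these balls.

The pull-back by $\iota$ of the volume form of $\Gamma_g$ lies between $C^{-1}$ and $CL^{2m}$
times the volume form of $Y$. We obtain a closed subspace of the Bergman space of $\Omega_I^t$,
of codimension at most $CN^m\vol(\Gamma_g)$, on which the restriction to $\Omega_I^{t+1}$ has
norm at most $CL^me^{-4N}$. Let $P_I'$ be the orthogonal projection on this subspace. It is
enough to write $\rho P_I=\rho(P_I-P_I')+\rho P_I'$, to conjugate by $J_I$, and to take the sum
over $I$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_graph}.}
By Lemmas \ref{lemma_factor} and \ref{lemma_rank}, the identity of $\Hc$ is equal to
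$R_1+R_2$, with
$${\rm rank}(R_1)\leq CN^m\vol(\Gamma_g)\quad\mbox{and}\quad\|R_2\|\leq CL^{b+3m}e^{-4N}.$$
Choose $N:=C'\log L$, where the constant $C'$ is large enough so that $N\geq 1$ and
$\|R_2\|\leq 1/2$. Then, $R_1$ is invertible on $\Hc$. Hence,
$\dim\Hc\leq c\,\vol(\Gamma_g)(\log L)^m$.
\hfill $\square$

\section{Periodic points}
\label{periodic}

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $k\geq 1$. Let $\Gamma$
be a closed complex subspace of $X\times X$, for example the graph of a meromorphic
correspondence. The space of {\it cycles of length $n$} of $\Gamma$ is
$$Z_n:=\big\{(x_j)\in X^{\Z/n\Z},\ (x_j,x_{j+1})\in\Gamma\ \mbox{for every } j\big\}.$$

Let $f$ be a meromorphic self-map of $X$, with indeterminacy set $I(f)$. Consider the points
$x$ such that $x,f(x),\ldots,f^{n-1}(x)$ are outside $I(f)$, and which are isolated solutions
of $f^n(x)=x$. We denote by $P_n(f)$ the number of these points, counted with multiplicity.

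\begin{theorem} \label{th_meromorphic}
For every $\Gamma$, there is a constant $c>0$ such that $\nu(Z_n)\leq c^n$ for $n\geq 1$. In
particular, every meromorphic self-map $f$ of a compact complex manifold satisfies
$$P_n(f)\leq c^n$$
for some constant $c$. The Artin-Mazur zeta function $\exp\sum P_n(f)t^n/n$ has a positive
radius of convergence.
\end{theorem}
\begin{proof}
The first assertion is Theorem \ref{th_products} with $r=q=2$. Let $\Gamma$ be the graph of
$f$ and $x$ a point as above. Near the cycle $(x,f(x),\ldots,f^{n-1}(x))$, the equations of
$Z_n$ are $x_{j+1}=f(x_j)$, with $f$ holomorphic. Eliminating $x_1,\ldots,x_{n-1}$, we see that
this germ of $Z_n$ is isomorphic to the germ of $\{f^n(x_0)=x_0\}$ at $x$. Hence,
$P_n(f)\leq\nu(Z_n)$.
\end{proof}

Assume now that $f$ is holomorphic. Let $\Fix(f^n)$ be the complex subspace $\{f^n(x)=x\}$. As
in \cite{Vu}, the {\it algebraic entropy} of $f$ is
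$$h_a(f):=\max_{0\leq p\leq k}\ \limsup_{n\rightarrow\infty}\frac1n
\log\int_X(f^n)^*\omega^p\wedge\omega^{k-p}.$$
It does not depend on $\omega$. We denote by $h_t(f)$ the topological entropy.

\begin{theorem} \label{th_holomorphic}
Let $f$ be a holomorphic self-map of $X$. There is a constant $c>0$ such that
$$P_n(f)\leq\nu(\Fix(f^n))\leq cn^k\int_X\big(\omega+(f^n)^*\omega\big)^k
\quad\mbox{for } n\geq 1.$$
In particular, we have
$$\limsup_{n\rightarrow\infty}\frac1n\log\nu(\Fix(f^n))\leq h_a(f)\leq h_t(f).$$
\end{theorem}
\begin{proof}
We apply Theorem \ref{th_graph} to $Y=Y'=X$, $g=f^n$ and $B$ the diagonal. We have
$\log L\leq Cn$, and the above integral is equal to $k!\,\vol(\Gamma_{f^n})$. This gives the
first estimate. Expanding the integral, we see that its exponential rate of growth is $h_a(f)$.

The graph of $f^n$ is the image of the diagonal by $F^n$, where $F(x,y):=(x,f(y))$. Yomdin's
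theorem says that the rate of growth of the volume of a compact submanifold under a
$\mathscr{C}^\infty$ map is bounded by the topological entropy \cite{Yomdin}. Hence,
$h_a(f)\leq h_t(F)=h_t(f)$.
\end{proof}

\begin{example} \rm
The estimate is sharp on non-K\"ahler manifolds. Let $X$ be the Hopf manifold obtained as the
quotient of $\C^k\setminus\{0\}$ by $z\mapsto 2z$, with $k\geq 2$. Let $f$ be induced by
$(z_1^d,\ldots,z_k^d)$, with $d\geq 2$. It preserves the elliptic fibration
$X\rightarrow\mathbb{P}^{k-1}$ and acts on the fibers by similarities of ratio $d$. The map
induced by $f^n$ on the base has $(d^{kn}-1)/(d^n-1)$ fixed points, and there are $(d^n-1)^2$
fixed points above each of them. So $P_n(f)=(d^n-1)(d^{kn}-1)$. The entropy of the map on the
base is $(k-1)\log d$ \cite{Gromov}. Bowen's inequality for factor maps \cite{Bowen} gives
$h_t(f)\leq(k+1)\log d$. Hence, the two inequalities between rates in Theorem
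\ref{th_holomorphic} are equalities.
\end{example}

Arnold asked how fast the complexity of the intersection of a submanifold with the iterates of
another one can grow \cite{Arnold}. For germs of holomorphic maps and of curves, Gignac showed
that intersection multiplicities can grow arbitrarily fast \cite{Gignac}. This is impossible
for germs of global objects on a compact manifold.

\begin{corollary} \label{cor_arnold}
Let $f$ be a meromorphic self-map of $X$, and let $V$, $W$ be closed complex subspaces of $X$.
Consider the isolated points $x$ of $V\cap f^{-n}(W)$ such that $x,\ldots,f^{n-1}(x)$ are
outside $I(f)$. Their number, counted with multiplicity, is at most $c^n$ for some constant
$c$. If $f$ is holomorphic and $V$ is a connected submanifold of dimension $m\geq 1$, then
$$\nu\big(V\cap f^{-n}(W)\big)\leq cn^m\int_V\big(\omega+(f^n)^*\omega\big)^m.$$
\end{corollary}
\begin{proof}
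Let $\Gamma$ be the graph of $f$. We apply Theorem \ref{th_products} to the system in
$x_0,\ldots,x_n$ given by $(x_0,x_0)\in V\times X$, $(x_n,x_n)\in W\times X$ and
$(x_j,x_{j+1})\in\Gamma$ for $0\leq j<n$. The first assertion follows as in Theorem
\ref{th_meromorphic}. For the second one, we apply Theorem \ref{th_graph} to the restriction
of $f^n$ to $Y=V$, with $Y'=X$ and $B=V\times W$.
\end{proof}

\begin{remarks} \rm \label{rk_final}
{\bf a.} By Remark \ref{rk_singular}, the number of isolated cycles, counted without
multiplicity, also grows at most exponentially on any compact reduced complex space.

{\bf b.} When $f$ has points of indeterminacy, Theorem \ref{th_meromorphic} is less precise
than the results of \cite{DNT,Vu} for K\"ahler manifolds and for surfaces. These papers count
all the isolated points of the intersection of the diagonal with the graph of $f^n$, including
those whose orbit meets $I(f)$, and they bound the rate of growth by the algebraic entropy. We
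do not prove these refinements on a general manifold, nor the finiteness of the entropy of a
meromorphic map.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{Arnold}
V.I. Arnold, Dynamics of complexity of intersections, {\it Bol. Soc. Brasil. Mat.} {\bf 21}
(1990), 1--10.

\bibitem{ArtinMazur}
M. Artin and B. Mazur, On periodic points, {\it Ann. of Math.} {\bf 81} (1965), 82--99.

\bibitem{Asaoka}
M. Asaoka, Abundance of fast growth of the number of periodic points in 2-dimensional
area-preserving dynamics, {\it Comm. Math. Phys.} {\bf 356} (2017), 1--17.

\bibitem{BDG}
F. Babaee, T.-C. Dinh and D. Green-Tripp, B\'ezout inequalities and projection formulas for
analytic and tropical currents, {\tt arXiv:2612.20779}.

\bibitem{Berman}
R. Berman, Bergman kernels and local holomorphic Morse inequalities, {\it Math. Z.} {\bf 248}
(2004), 325--344.

\bibitem{BSW}
J.-M. Bismut, S. Shen and Z. Wei, {\it Coherent sheaves, superconnections, and
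Riemann-Roch-Grothendieck}, Progress in Mathematics {\bf 347}, Birkh\"auser, 2023.

\bibitem{Block}
J. Block, Duality and equivalence of module categories in noncommutative geometry, in {\it A
celebration of the mathematical legacy of Raoul Bott}, CRM Proc. Lecture Notes {\bf 50}, Amer.
Math. Soc., 2010, 311--339.

\bibitem{BottTu}
R. Bott and L.W. Tu, {\it Differential forms in algebraic topology}, Springer, 1982.

\bibitem{Bowen}
R. Bowen, Entropy for group endomorphisms and homogeneous spaces, {\it Trans. Amer. Math. Soc.}
{\bf 153} (1971), 401--414.

\bibitem{CartanSerre}
H. Cartan and J.-P. Serre, Un th\'eor\`eme de finitude concernant les vari\'et\'es analytiques
compactes, {\it C. R. Acad. Sci. Paris} {\bf 237} (1953), 128--130.

\bibitem{DNT}
T.-C. Dinh, V.-A. Nguy\^en and T.T. Truong, Growth of the number of periodic points for
meromorphic maps, {\it Bull. Lond. Math. Soc.} {\bf 49} (2017), 947--964.

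\bibitem{DinhSibonySurvey}
T.-C. Dinh and N. Sibony, Equidistribution problems of complex dynamics in higher dimension,
{\it Internat. J. Math.} {\bf 28} (2017), {\tt arXiv:1611.03598}.

\bibitem{DinhSibonyDensity}
T.-C. Dinh and N. Sibony, Density of positive closed currents, a theory of non-generic
intersections, {\it J. Algebraic Geom.} {\bf 27} (2018), 497--551.

\bibitem{Gignac}
W. Gignac, On the growth of local intersection multiplicities in holomorphic dynamics: a
conjecture of Arnold, {\it Math. Res. Lett.} {\bf 21} (2014), 713--731.

\bibitem{Gromov}
M. Gromov, On the entropy of holomorphic maps, {\it Enseign. Math.} {\bf 49} (2003), 217--235.

\bibitem{Hormander}
L. H\"ormander, $L^2$ estimates and existence theorems for the $\dbar$ operator, {\it Acta
Math.} {\bf 113} (1965), 89--152.

\bibitem{Kaloshin}
V. Kaloshin, Generic diffeomorphisms with superexponential growth of number of periodic orbits,
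{\it Comm. Math. Phys.} {\bf 211} (2000), 253--271.

\bibitem{MichaelSimon}
J.H. Michael and L.M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of
$\mathbb{R}^n$, {\it Comm. Pure Appl. Math.} {\bf 26} (1973), 361--379.

\bibitem{Siegel}
C.L. Siegel, Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten, {\it Nachr.
Akad. Wiss. G\"ottingen} (1955), 71--77.

\bibitem{ToledoTong}
D. Toledo and Y.L.L. Tong, Duality and intersection theory in complex manifolds I, {\it Math.
Ann.} {\bf 237} (1978), 41--77.

\bibitem{Vu}
D.-V. Vu, Densities of currents and complex dynamics, {\tt arXiv:1902.00666}.

\bibitem{Witten}
E. Witten, Supersymmetry and Morse theory, {\it J. Differential Geom.} {\bf 17} (1982),
661--692.

\bibitem{XiaZhang}
M. Xia and K. Zhang, A counterexample to the bounded mass property, {\tt arXiv:2608.21053}.

\bibitem{Yomdin}
Y. Yomdin, Volume growth and entropy, {\it Israel J. Math.} {\bf 57} (1987), 285--300.

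\end{thebibliography}

\end{document}
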